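\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\renewcommand{\O}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bB}{\mathbf B}
\newcommand{\bO}{\mathbf O}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
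\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cc}{\mathsf c}
\newcommand{\st}{\operatorname{st}}
\newcommand{\HO}{\operatorname{HO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{$p$-adic nowhere density of Hecke orbits in $p$-rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a subvariety $Z$ of positive codimension in the Siegel moduli space over $\C_p$, a conjecture formulated by Fu predicts that the Hecke orbit of $Z$ is $p$-adically nowhere dense. We prove this on the locus of good reduction of $p$-rank zero, for all $p$, all $Z$ and all Newton polygons that occur there. For example, in dimension $g\geq 4$, every principally polarised abelian variety of $p$-rank zero over $\overline{\mathbb F}_p$ has a dense open set of lifts that are not isogenous to a Jacobian.

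The proof follows a sequence of isogenies of growing degree through the finitely many scales at which it degenerates. It uses a rigidity theorem for invariant subschemes of deformation spaces of $p$-divisible groups.
\end{abstract}

\section{Introduction}
Let $S$ be the moduli space of principally polarised abelian varieties of dimension $g$, with a full level structure of order $\geq 3$ prime to $p$. The Hecke orbit $\HO(Z)$ of a subvariety $Z$ consists of all points that admit an isogeny to a point of $Z$ respecting the polarisations up to a scalar. Over the complex numbers, the Hecke orbit of a single point is already dense, because $\Sp_{2g}(\Q)$ is dense in $\Sp_{2g}(\R)$.

Over $\C_p$ one expects the opposite. Maulik--Poonen showed that in a smooth proper family with good reduction, the locus where the Picard number jumps is nowhere dense \cite[Theorem~1.7]{MP}. The following is the Siegel case of a folklore conjecture on Shimura varieties, stated by Fu.

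\begin{Conjecture}[{\cite[Conjecture~1.3]{Fu1}}]\label{c:Fu}
Let $Z\subseteq S_{\C_p}$ be a closed subvariety with $\dim Z<\dim S_{\C_p}$. Then $\HO(Z)$ is nowhere dense in $S(\C_p)$.
\end{Conjecture}

On the good reduction locus, the theorem of Maulik--Poonen gives this when $Z$ is a point or has extra endomorphisms. According to \cite{Fu2}, Engel and Shankar can treat Shimura subvarieties by the same method. For arbitrary $Z$, Fu has proved the analogous statement for unitary Shimura varieties that are uniformised by Drinfeld spaces \cite{Fu2}. There $Z$ is covered by translates of finitely many affinoids in a period domain on which the relevant $p$-adic group acts properly. Nothing of this kind holds for $S$: isogenies of large $p$-power degree push points to the boundary of their residue discs. Without quasi-compactness, an analytic curve can have a dense orbit under a $p$-adic group \cite{Fu3}.

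\subsection{Hecke orbits in $p$-rank zero}
Let $S^0\subseteq S(\C_p)$ be the open and closed set of points with good reduction of $p$-rank zero. Thus any Newton polygon without the slopes $0$ and $1$ is allowed. We prove Conjecture~\ref{c:Fu} on this set.

\begin{Theorem}\label{t:main}
Let $p$ be any prime, let $g\geq 1$, and let $Z\subseteq S_{\C_p}$ be a closed subvariety with $\dim Z<g(g+1)/2$. Then $\HO(Z)\cap S^0$ is nowhere dense.
\end{Theorem}

We do not treat positive $p$-rank or bad reduction, see \S\ref{s:open}. For the Torelli locus, the theorem gives a $p$-adically open form of the existence of abelian varieties over $\overline{\Q}$ that are not isogenous to a Jacobian \cite{CO,Tsi}.

\begin{Corollary}\label{c:jac}
For $g\geq 4$, there is a dense open subset of $S^0$ no point of which is isogenous to a Jacobian, with or without regard to polarisations.
\end{Corollary}

\subsection{Invariant subschemes of deformation spaces}
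Away from the supersingular locus, central leaves have positive dimension, and one has to control how closely a sequence of isogenous points can approach a subvariety of a leaf. Our tool for this is Theorem~\ref{t:rigid}. It concerns an irreducible closed subscheme $Y$ of the deformation space of a polarised $p$-divisible group $\X$, such that $Y$ is stable under an open subgroup of $\Aut(\X)$ and is generically contained in a central leaf. Roughly, it says that inside this leaf, $Y$ is generically cut out by the tensors of $\X$ that extend to $Y$.

This is in the tradition of Chai's rigidity theorem \cite{Chai} and of the work of D'Addezio--van Hoften on Hecke orbits in characteristic $p$ \cite{DvH}. For Lubin--Tate space, the invariant subschemes have recently been classified \cite{OAI,Ma}. We take the link between monodromy and descent along the perfection from \cite{DvH}, and we use an argument of de Jong, Tsuzuki and D'Addezio on minimal slopes \cite{dJ,Tsu,DA}. The idea of producing a subgroup from the infinitesimal displacements along a subvariety is that of formal intersection theorems in the style of Ax; compare the version in positive characteristic announced by Kowalski \cite[\S6.1]{Kow}.

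\subsection{Overview of the proof}
Suppose that $\HO(Z)$ is dense in a ball. We then find $x_n\in \HO(Z)$ converging to a generic Berkovich point $\eta$ of the ball, together with isogenous points $A_n\in Z$. The key claim is that the algebraic relations satisfied by the ultralimit of the $A_n$ depend only on $\eta$ and on the shape of the isogenies, and not on how the $x_n$ approach $\eta$. If the $p$-parts of the isogenies are unbounded, an infinitesimal change of level structure on $x_n$ moves $A_n$ by a fixed unipotent Hecke operator. So the limit has a very large stabiliser, which forces it to be Zariski dense. This contradicts $A_n\in Z$.

The deformation parameters of $A_n$ tend to the boundary at several different speeds. In \S\ref{s:flow} we make each of these visible by applying a large power of Frobenius, and show that each resulting $p$-divisible group is determined by $\eta$. At every scale, this locates $A_n$ up to a movement along a central leaf. In \S\ref{s:points} we remove this ambiguity by induction on the scale. The Zariski closure $Y$ obtained at the previous scale depends only on $\eta$, so it inherits the symmetries of $\eta$. By the rigidity theorem, the position relative to $Y$ is then measured by tensors, and these are again determined by $\eta$.

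\subsection*{Notation}
We write $C=\C_p$, $k=\overline{\mathbb F}_p$ and $d=g(g+1)/2$. Valuations are denoted by $v$. Polarisations of $p$-divisible groups are taken up to $\Z_p^\times$. We set $q=p^{(2g)!}$ and $\phi=\varphi^{(2g)!}$, where $\varphi$ is the Frobenius. Every isocrystal $D$ over $k$ that occurs below has a basis of $\phi$-eigenvectors with eigenvalues in $p^\Z$, and matrices refer to such a basis. A \emph{tensor} of $D$ is such an eigenvector in some $D^{\otimes m}$. Extending the algebraically closed base field creates no new tensors or sub-isocrystals.

Let $E$ be a complete algebraically closed non-archimedean field of characteristic $p$. For $r>0$ let $v_r(\sum p^j[y_j])=\inf_j(j+rv(y_j))$. Let $B_E$ be the completion of $W(\O_E)[1/p[\varpi]]$ for all $v_r$, and let $B_E^+$ be the closure of $W(\O_E)[1/p]$. We use the following facts from \cite[\S1]{FF}. The function $r\mapsto v_r(y)$ is concave, and $v_r(\phi y)=v_{qr}(y)$. It is bounded below if and only if $y\in W(\O_E)[1/p]$. For $y\in B_E^+$ it is non-decreasing and tends to $v_p(\bar y)$, where $\bar y$ is the reduction to the residue field. For a matrix, $v_r$ is the minimum over its entries.

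We write $M(X)$ for the covariant Dieudonn\'e module of $X$ over a perfect ring, normalised to have slopes in $[-1,0]$. Over a perfect valuation ring it determines $X$. For $X,X'$ over $\O_E$, quasi-isogenies modulo $\varpi$ correspond bijectively to isomorphisms of $\varphi$-modules $M(X)\otimes B_E\cong M(X')\otimes B_E$, and these are defined over $B_E^+$ \cite[Theorem~A]{SW}, \cite[\S11]{FF}. We call them \emph{rigidity isomorphisms}.

\section{Preparations: invariant subschemes}\label{s:rigid}
This section proves the rigidity theorem. It is independent of the rest of the article.

\subsection{The monodromy algebra}
Let $\X$ be a $p$-divisible group over $k$ with isocrystal $D$. Let $R_0$ be a domain that is a quotient of the universal deformation ring of $\X$ in characteristic $p$, and let $\cX$ be the $p$-divisible group over $R_0$. Let $\kappa_0\subseteq\kappa^s\subseteq\kappa$ be the fraction field with its separable and algebraic closure. We assume that we are given an isomorphism
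\[h:\cX_\kappa\xrightarrow{\sim}\X'_\kappa\]
with $\X'$ defined over $k$, and we write $D'$ for the isocrystal of $\X'$.

Let $\fu\subseteq\operatorname{End}(D')$ be the part of negative slope, which consists of the endomorphisms that lower slopes. By a subalgebra of $\fu$ we mean a $\varphi$-stable Lie subalgebra. For a subalgebra $\mathfrak a$, or a quotient of one, let $U_{\mathfrak a}$ be the universal cover of a $p$-divisible group with isocrystal $\mathfrak a$, endowed with the Baker--Campbell--Hausdorff group law. Its ring of functions has the form $k[\![x_1^{1/p^\infty},\dots,x_e^{1/p^\infty}]\!]$. The group $U_\fu$ is the identity component of the group of self-quasi-isogenies of $\X'$ \cite[\S4.2]{CS}. The automorphisms of $\X'$ in $U_\fu$ form an affine group scheme $T$. It is the inverse limit of its images $T_n$ in the automorphism schemes of $\X'[p^n]$, and these are finite.

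Comparing the two pullbacks of $h$ gives a cocycle
\[\cc\in T(\kappa\otimes_{\kappa^s}\kappa).\]
\begin{Definition}
The \emph{monodromy algebra} of $R_0$ is the smallest subalgebra $\fb\subseteq \fu$ such that $\cc$ lies in $U_\fb$.
\end{Definition}
The Galois group of $\kappa_0$ changes $h$ by elements of $\Aut(\X')$, and these normalise $\fb$.

\subsection{Bounded tensors}
Every continuous $k$-algebra map $z:R_0\to\O_E$ comes with a rigidity isomorphism $\rho_z:D\otimes B_E\to M(z^*\cX)\otimes B_E$. We call a tensor $e\in D^{\otimes m}$ \emph{bounded} on $R_0$ if $\rho_z(e)\in M(z^*\cX)^{\otimes m}[1/p]$ for all $E$ and $z$.

\begin{Proposition}\label{p:tensors}
There is a perfect $R_0$-algebra $R_1\subseteq\kappa$, and for each bounded tensor $e$ an element $\tilde e\in M(\cX_{R_1})^{\otimes m}[1/p]$, such that:
\begin{enumerate}
\item Every $z$ extends to a map $R_1\to\O_E$ that sends each $\tilde e$ to $\rho_z(e)$.
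\item For any $R_0$-embedding $R_1\to\kappa$, the annihilator in $\fu$ of the tensors $h(\tilde e)$ is $\fb$.
\end{enumerate}
\end{Proposition}
\begin{proof}
The case $R_0=k$ is trivial. Otherwise, choose a divisorial valuation $w$ of $\kappa_0$ centred at the maximal ideal $\fm$. Write its completed valuation ring as $\ell_0[\![t]\!]$, and let $\ell$ be an algebraic closure of $\ell_0$. We get an injective map $\alpha:R_0\to\O_{E_0}$, where $E_0\supseteq\kappa$ is the completed algebraic closure of $\ell(\!(t)\!)$.

Since $R_0$ is a complete local domain, Izumi's theorem \cite{Rees} says that $w$ is at most a constant multiple of the $\fm$-adic order. So for each $z$ there is $\epsilon>0$ with $v\circ z\geq\epsilon w$. Consequently, $z$ extends continuously to the closure $R_\infty\subseteq\O_{E_0}$ of the perfection of $R_0$. Set $R_1=R_\infty\cap\kappa$.

Let $\phi e=p^ae$. By Dwork's trick, $\rho_z(e)=\lim z(y_n)$ for a sequence $y_n=p^{-an}\phi^n(y_0)$ with coordinates in $W(R_0^{\mathrm{perf}})[1/p]$ that does not depend on $z$. Suppose only that $\rho_\alpha(e)$ has coordinates in $p^{-c}W(\O_{E_0})$. The parts of the Teichm\"uller expansions of the $y_n$ below $p^{-c}$ then tend to $0$, and the remaining coefficients converge one by one. So $\tilde e:=\rho_\alpha(e)$ has Teichm\"uller coefficients in $R_\infty$. They also lie in $\kappa$, because $\tilde e$ is an eigenvector. The inequality $v_r(z(y))\geq v_{\epsilon r}(y)$ now gives $z(\tilde e)=\rho_z(e)$. This proves part 1, and shows that boundedness can be tested at $\alpha$.

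For part 2 it is enough to treat the given embedding, since $\fb$ is Galois stable. Let $\fb'$ be the annihilator. As $\cX$ is constant modulo $t$, Dwork's trick exhibits $\rho_\alpha(e)$ as a horizontal section whose coordinates are power series in $t$ over the fraction field of a Cohen ring of $\ell_0$. If $e$ is bounded, so are their coefficients. Then $\tilde e$ is a section of the isocrystal of $\cX$ over $\ell_0(\!(t)\!)$, and so it is fixed by the analogue of $\cc$ for this field. A $p$-basis of $\kappa_0$ is also one of its completion. Hence $\cc\in U_{\fb'}$, that is, $\fb\subseteq\fb'$.

Conversely, a unipotent group is the pointwise stabiliser of its invariant tensors. It therefore suffices to show that $\fb'$ kills the space $N_0$ of $\fb$-invariants of a given slope $\nu$ in $D'^{\otimes m}$. Let $\cE^\dagger\subseteq\cE$ be the bounded Robba ring and the Amice ring of $\ell(\!(t)\!)$, and let $\wt\cE^\dagger\subseteq\wt\cE$ be their analogues for its algebraic closure. The tensors in $N_0$ are fixed by $\cc$. Sections of crystals satisfy descent along the perfection \cite{Dr}, so these tensors are horizontal sections over $\ell(\!(t)\!)^{\mathrm{sep}}$. As $N_0$ is Galois stable, it defines an isoclinic $(\varphi,\nabla)$-submodule $N$ of the $m$-th tensor power of the isocrystal of $\cX$ over $\cE$.

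Let $\overline N$ be the smallest $\cE^\dagger$-subspace whose $\cE$-span contains $N$. It is a $(\varphi,\nabla)$-submodule, and $\overline N^\vee\to N^\vee$ is injective. We now follow \cite{Tsu,DA} and use two results of de Jong \cite[\S5, \S8]{dJ}: the map $\cE\otimes_{\cE^\dagger}\wt\cE^\dagger\to\wt\cE$ is injective, and for a $\varphi$-module over $\cE^\dagger$, the eigenvectors of largest generic slope are defined over $\wt\cE^\dagger$. Together they show that the eigenvectors of largest slope of $\overline N^\vee$ inject into $N^\vee\otimes\wt\cE$. So this slope is $-\nu$, with multiplicity at most the rank of $N$. In other words, $N$ is the part of smallest slope of $\overline N$.

Over the Robba ring, $\rho_\alpha$ trivialises the connection, so the line $\det\overline N$ is spanned by $\rho_\alpha(e)$ for a tensor $e$. Units of the Robba ring lie in $\cE^\dagger$, so $e$ is bounded. Thus $\fb'$ preserves $\overline N$. Since it lowers slopes, it kills $N$.
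\end{proof}

\subsection{The rigidity theorem}
\begin{Theorem}\label{t:rigid}
Let $\X$ be principally polarised, with polarised deformation ring $R$ in characteristic $p$. Assume that $R_0=R/\fq$, where $\fq$ is stable under an open subgroup $\Lambda$ of the polarised automorphism group of $\X$.

Then for every $\sigma_0:\kappa\to\O_E$ and every $u\in U_\fb(\O_E)$, there is $\sigma:\kappa\to\O_E$ that agrees with $\sigma_0$ on $\kappa^s$ modulo some pseudo-uniformiser $\varpi$, and such that $(\sigma_0\otimes\sigma)(\cc)=u$ modulo $\varpi$.
\end{Theorem}

A \emph{character} of $\fb$ will mean a non-zero quotient $\chi$ of the isocrystal $\fb/[\fb,\fb]$.

\begin{Lemma}\label{l:thick}
Let $T'\subseteq T\cap U_\fb$ be a closed subgroup scheme over $\kappa$ that is not killed by any character. If all $p$-power roots of a function $f$ on $U_{\fb,\kappa}$ vanish on $T'$, then $f=0$.
\end{Lemma}
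\begin{proof}
Call a closed subscheme of $U_{\mathfrak a}$ thick if its ideal is contained in an ideal of definition. A function all of whose roots vanish on a thick subscheme is zero.

Let $\mathcal G$ be a connected $p$-divisible group. The images in $\mathcal G[p^n]$ of a closed subgroup of $T_p\mathcal G$ come from a single Dieudonn\'e submodule of $M(\mathcal G)$. So either the subgroup is killed by a non-zero quotient of the isocrystal, or it contains some $p^nT_p\mathcal G$ and is thick.

Let $\fb=\fb^1\supseteq\fb^2\supseteq\cdots$ be the lower central series. By assumption, the image of $T'$ in $U_{\fb^1/\fb^2}$ is thick. The image of $T'\cap U_{\fb^j}$ in $U_{\fb^j/\fb^{j+1}}$ contains the $j$-fold commutators. If a non-zero quotient killed it, the corresponding multilinear map on $U_{\fb^1/\fb^2}$ would vanish on a thick subscheme, hence identically. This contradicts the surjectivity of the bracket. So all these images are thick.

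Suppose that $f$ and its roots vanish on $T'\cdot U_{\fb^{j+1}}$. Then the roots of the function $(t,u)\mapsto f(tu)$ on $T'\times U_{\fb^j}$ vanish on the product of $T'$ with a thick subscheme. So $f$ and its roots vanish on $T'\cdot U_{\fb^j}$. The lemma follows by descending induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
Let $\wt\Lambda$ be the group of pairs consisting of an element of $\Lambda$ and an extension of its action to $\kappa$. It changes $h$ by automorphisms of $\X'$, and hence conjugates $\cc$ by them. As $\Aut(\X')$ acts on each $T_n$ through a finite quotient, every coordinate of $\cc$ has a finite orbit.

Let $k_2\subseteq\kappa$ be the algebraically closed field of elements with finite $\wt\Lambda$-orbit, and let $k_1=k_2\cap\kappa^s$. A normalised minimal $(\kappa^s)^p$-linear relation between elements of $k_1$ has coefficients with finite orbits. So $\kappa^s/k_1$ is separable, and $\kappa^\natural:=\kappa^s\otimes_{k_1}k_2$ is a subfield of $\kappa$.

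\emph{Step 1: a subgroup.} Let $T'\subseteq T_\kappa$ be the scheme-theoretic image of the restriction of $\cc$ to $\kappa\otimes_{\kappa^\natural}\kappa$, viewed over the first factor. Its image in $T_{n,\kappa}$ has finite $\wt\Lambda$-orbit, so $T'$ is defined over $k_2$. On the triple tensor product over $\kappa^\natural$, the three $\kappa$-structures agree on $k_2$. Hence $(\cc_{12},\cc_{23})$ has scheme-theoretic image $T'\times T'$. Its product $\cc_{13}$ lies in $T'$. So $T'$ is closed under multiplication, and being profinite, it is a subgroup scheme.

\emph{Step 2: no character kills $T'$.} Suppose that $\chi$ does. The cocycle $\chi(\cc)$ is then trivial on $\kappa\otimes_{\kappa^\natural}\kappa$, so by flat descent its coordinates lie in
\[\kappa^\natural\otimes_{\kappa^s}\kappa^\natural=\kappa^s\otimes_{k_1}(k_2\otimes_{k_1}k_2).\]
Having finite orbits, they lie in $k_2\otimes_{k_1}k_2$.

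Consider the intersection of the kernels of the maps $(1,\gamma):R\hot R\to R_0$ for $\gamma\in\Lambda$. It is stable under $\Lambda\times\Lambda$. Passing to an open subgroup does not change $k_2$, so we may assume that this ideal stays the same when $\Lambda$ is shrunk further, and that $\Lambda\times\Lambda$ fixes its minimal primes. The component containing the diagonal then contains all the graphs, so the ideal is prime. Let $R_2$ be the quotient, which carries the deformation $\cX\times\cX$ of $\X\times\X$.

The two embeddings $\kappa_0\to\Frac R_2$ agree on $k_2\cap\kappa_0$, since each element of this field is fixed by an open subgroup. This field is algebraically closed in $\kappa_0$. We can therefore extend them to embeddings of $\kappa$ into an algebraic closure of $\Frac R_2$ that agree on $k_2$. The cocycle $(\cc_1,\cc_2)$ of $R_2$ then satisfies $\chi(\cc_1)=\chi(\cc_2)$. So the monodromy algebra of $R_2$ does not contain $0\oplus\fb$.

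On the other hand, let $H\subseteq\Sp(D)$ and $H_2\subseteq\GL(D)\times\GL(D)$ be the groups fixing the bounded tensors of $R_0$ and $R_2$. Using the projections and the diagonal, we see that $H_2$ lies between the diagonal of $H$ and $H\times H$. It is normalised by $\Lambda\times\Lambda$. The Zariski closure of $\Lambda$ is the Levi subgroup $G_0\subseteq\GSp(D)$ that preserves the slope decomposition. Hence the normal subgroup $H_1=\{u: (1,u)\in H_2\}$ of $H$ contains $[G_0,H]$. The centraliser of $G_0$ is its centre, so the identity component of $H/H_1$ is a torus. Thus $(1,u)\in H_2$ for every unipotent $u\in H$.

This property of the two families of tensors is insensitive to extension of scalars. Via the rigidity isomorphism at the point $\alpha$ of $R_2$, it therefore passes to the $\tilde e$. By Proposition~\ref{p:tensors}, the monodromy algebra of $R_2$ contains $0\oplus\fb$, a contradiction.

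\emph{Step 3: conclusion.} Choose a $p$-basis $t_1,\dots,t_e$ of $\kappa_0$ among the coordinates of $R$. Taylor expansion $t_i\mapsto t_i+\delta_i$ defines a map
\[\kappa\to\mathcal D:=\kappa[\![\delta_1^{1/p^\infty},\dots,\delta_e^{1/p^\infty}]\!],\qquad\text{and}\qquad \mathcal D/(\delta_1,\dots,\delta_e)=\kappa\otimes_{\kappa^s}\kappa.\]
The point $\cc$ lifts uniquely to $\mathcal D$, which gives $\cc^*:\O(U_{\fb,\kappa})\to\mathcal D$. The kernel of $\cc^*$ is closed under $p$-th roots and vanishes on $T'$. By Lemma~\ref{l:thick}, it is zero.

Points of $U_\fb$ preserve the polarisation. Twisting the trivial deformation of $\cX_\kappa$ by the universal point therefore defines a lift $R\to\O(U_{\fb,\kappa})$ of $R\to\kappa$. Here we use Serre--Tate theory and the fact that $R$, a completed local ring of $S_k$, is relatively perfect over $S_k$. The composition of this lift with $\cc^*$ is the Taylor expansion. So the $\delta_i$ are images of topologically nilpotent elements, and $\cc^*$ is an isomorphism. The pair $(\sigma_0,u)$ now defines a map $\mathcal D\to\O_E$, and we take for $\sigma$ its composition with the Taylor expansion.
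\end{proof}

\section{Generic points of the Rapoport--Zink tower}\label{s:generic}
In this section we choose the point $\eta$. Fix a point of $S(k)$ of $p$-rank zero. Let $\X_0$ be its polarised $p$-divisible group, $D$ its isocrystal and $\cM$ its residue disc over $\breve\Q_p$. Let $\cM_\infty\to\cM$ be the $\GSp_{2g}(\Z_p)$-torsor of symplectic bases of the Tate module. We order these so that the $i$-th vector pairs with the $(2g+1-i)$-th. Fix a non-empty open set $\mathcal W\subseteq\cM(C)$.

\subsection{Open monodromy}
\begin{Lemma}\label{l:lie}
Let $\fh\subseteq\mathfrak{sp}_{2g}$ be the Lie algebra of a reductive subgroup. If $\fh$ contains the nilradical $\mathfrak n$ of a proper parabolic subalgebra, then $\fh=\mathfrak{sp}_{2g}$.
\end{Lemma}
\begin{proof}
The trace form gives $\mathfrak{sp}_{2g}=\fh\oplus\fh^\perp$. Then $\fh^\perp+[\fh^\perp,\fh^\perp]$ is an ideal contained in the parabolic subalgebra $\mathfrak n^\perp$, so it is zero.
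\end{proof}

For a closed polydisc and $\beta\in\R_{>0}^d$, let $\eta_\beta$ be the Gauss point at which the coordinates have valuations $\beta$. The first half of the next proof is a case of a theorem of Chen \cite{Chen}, see also \cite{Fu1}. The second half is Serre's Frattini argument.

\begin{Proposition}\label{p:monodromy}
There are a finite extension $L/\breve\Q_p$, a closed polydisc $\mathbb B\subseteq\cM_L$ with $\mathbb B(C)\subseteq\mathcal W$, and an open subgroup $K\subseteq\GSp_{2g}(\Z_p)$ with the following property. Over $\mathbb B$, the tower $\cM_\infty$ is a finite disjoint union of torsors under conjugates of $K$, each of which has exactly one point above each $\eta_\beta$.
\end{Proposition}
\begin{proof}
Choose $L$ such that $\mathcal W$ has an $L$-point. The period map is \'etale, and $L$ has infinite transcendence degree over $\Q_q$. So we find an $L$-point $x_0\in\mathcal W$ whose Hodge filtration is generic over $\Q_q$, for the $\Q_q$-structure on $D$ given by eigenvectors.

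The Tannakian group $H_0\subseteq\GSp(D)$ of this filtered isocrystal is the stabiliser of certain sub-isocrystals of tensor constructions, so it is defined over $\Q_q$. A cocharacter of $H_0$ splits the Hodge filtration. The Lagrangians that are split in this way form countably many $H_0$-orbits, defined over $\overline\Q_p$. By genericity, the orbit of the Hodge filtration is open. Hence $\operatorname{Lie}H_0$ contains the nilradical of the opposite Siegel parabolic. A non-zero proper subobject would therefore contain, or be contained in, the opposite Lagrangian. Then it or its quotient would have a single Hodge weight, hence an integral slope. This is excluded in $p$-rank zero.

So $H_0$ is reductive, and it contains $\Sp(D)$ by Lemma~\ref{l:lie}. As the similitude character is cyclotomic, the Galois image $K$ at $x_0$ is open.

After enlarging $L$, the group $K$ is pro-$p$. Its Frattini subgroup contains a principal congruence subgroup $K'$. Choose $\mathbb B$ around $x_0$ so small that the cover of level $K'$ is pulled back from its fibre at $x_0$. The monodromy group of $\mathbb B$ is then $K$. As $L$ is algebraically closed in the completed residue field of $\eta_\beta$, the decomposition group of $\eta_\beta$ surjects onto $K/K'$. It is therefore all of $K$.
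\end{proof}

We call these torsors \emph{sheets}. The points above the $\eta_\beta$ form the \emph{skeleton} of a sheet, a copy of $\R_{>0}^d$. Since $\Aut(\X_0)$ acts continuously on each finite level, every point of the skeleton is fixed by an open subgroup of $\Aut(\X_0)$.

\subsection{Natural flags}
Over $\cM_\infty$, the vector bundle $\mathcal V$ on the relative Fargues--Fontaine curve attached to $D$ contains $\O^{2g}$ as a modification along the Hodge--Tate filtration \cite[\S5--6]{SW}. Where this filtration is transversal to the span of the first $g$ basis vectors, $\mathcal V$ is an extension of $\O(1)^g$ by $\O^g$. There the standard flag of $\O^{2g}$ saturates to a flag of subbundles of $\mathcal V$, the \emph{initial flag}. This locus contains the skeleton, because each point of the skeleton is fixed by an open subgroup of $\GSp_{2g}(\Z_p)$.

We consider flags on the part of a sheet above a polyannulus $\{\beta\in Q\}$, where $Q$ is a box with rational vertices. Such a flag is \emph{natural} if it arises from the initial flag by finitely many of the following operations: shrinking $Q$, omitting steps, and refining a graded piece of constant Harder--Narasimhan polygon by its Harder--Narasimhan filtration \cite[Theorem~II.2.19]{FS}. There are countably many natural flags.

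\begin{Proposition}\label{p:generic}
There is $\beta$, with $1,\beta_1,\dots,\beta_d$ linearly independent over $\Q$, such that for every point $\eta$ above $\eta_\beta$ and every natural flag $\cF_\bullet$ near $\eta$:
\begin{enumerate}
\item The graded pieces of $\cF_\bullet$ have constant polygon near $\eta$.
\item If a tensor of $D$ lies in a sum of subbundles $\cF_{j_1}\otimes\dots\otimes\cF_{j_m}$ at $\eta$, then it does so near $\eta$.
\end{enumerate}
\end{Proposition}
\begin{proof}
We first work on the skeleton. Polygons are semicontinuous. So is the dimension of the $\Q_q$-space of tensors of given degree and slope that lie in a given subbundle. Where this dimension is locally constant, so is the space itself, because it varies continuously in a totally disconnected Grassmannian. By Baire's theorem, we can choose $\beta$ such that both statements hold along the skeleton near $\eta$.

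Over $C$, the preimage of a small polyannulus is covered by affinoid perfectoid spaces that are pro-finite-\'etale over it \cite{Sch}. Their Shilov boundaries lie above the skeleton. Part 2 now follows from the maximum principle.

For part 1, let $\mathcal G$ be a graded piece. We use the charts of \cite[\S V.3]{FS}, which classify filtered bundles with semistable graded pieces of prescribed increasing slopes. They are formally smooth over the stack of bundles, so they have \'etale local sections over their open image \cite[\S IV.3--IV.4]{FS}. Moreover, such a filtration splits at a point if and only if the bundle has the polygon of its associated graded. After shrinking the polyannulus and passing to a pro-finite-\'etale cover, $\mathcal G$ thus has a filtration with constant graded pieces that splits at every point above the skeleton. We need to see that it splits everywhere.

By induction on its length, it suffices to show that a class in $H^1(\mathcal N)$, for a constant bundle $\mathcal N$ of negative slopes, vanishes if it does so on the Shilov boundary. Choose an exact sequence $0\to\mathcal N\to\O^a\to\O(1)^b\to0$ \cite[\S II.3]{FS}. On a further pro-finite-\'etale cover, the class lifts to a section of $\O(1)^b$, that is, to a map to a perfect open polydisc. The Shilov boundary maps to a compact subset of $H^0(\O^a)=\Q_p^a$. A compact set of classical points is polynomially convex. So the whole space maps to $\Q_p^a$, and the class vanishes.
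\end{proof}

\section{Degenerating isogenies: Dieudonn\'e modules}\label{s:flow}
We now describe the Dieudonn\'e modules of a sequence of isogenous groups at all scales. Fix $\eta$ as in Proposition~\ref{p:generic}. Let $\cH$ be a completed algebraic closure of its residue field, and let $\xi\in\cM_\infty(\cH)$ be the associated point. By the choice of $\beta$, the residue field of $\cH$ is $k$. Let $\Lambda\subseteq\Aut(\X_0)$ be an open subgroup that fixes $\mathbb B$ and $\eta$. For $\gamma\in\Lambda$, the points $\gamma\xi$ and $\xi$ differ by an automorphism of $\cH$ over $L$.

\subsection{Realisations and times}
Fix a non-principal ultrafilter on $\mathbb N$. Limits, and the words ``almost all'', refer to it. Let $C^*$ be the complete ultrapower of $C$. Its tilt $F$ is the complete ultrapower of $C^\flat$, and we write $k_F$ for the residue field. Let $\bO$ be the ordinary ultrapower of $\O_{C^\flat}$. This is a valuation ring whose residue field $\mathbf k$ is the ultrapower of $k$.

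Let $\bB$ be the ring of sequences in $B_{C^\flat}$ that are bounded for each $v_r$. It is the period ring $B$ of the perfectoid ring of bounded sequences in $C^\flat$, whose adic spectrum is strictly totally disconnected. Passing to the limit defines a surjection $\st:\bB\to B_F$.

A \emph{time} is a sequence $\tau=(\tau_n)$ of non-negative integers. We write $\tau\ll\tau'$ if $\tau'_n-\tau_n\to\infty$, and we usually suppress $n$. Let
\[\st_\tau:\bO\to\O_F,\qquad (y_n)\mapsto\lim y_n^{q^{\tau_n}}.\]
Let $\fp_\tau^-$ be its kernel, and let $\fp_\tau^+$ be the preimage of the maximal ideal. On $k$, the map $\st_\tau$ is an automorphism over $\mathbb F_q$ that depends only on $\tau$. We omit this twist from the notation.

Fix sequences of integers $a_1\leq\dots\leq a_{2g}$ such that $a_i+a_{2g+1-i}$ does not depend on $i$.
\begin{Definition}
A \emph{realisation} is a sequence $x_n\in\cM_\infty(C)$ above $\mathbb B$, together with an $L$-embedding $\iota:\cH\to C^*$ such that $\lim x_n=\iota(\xi)$. An object attached to each realisation is \emph{standard} if it is the base change along $\iota$ of an object over $\cH$ or $\cH^\flat$ that does not depend on the realisation.
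\end{Definition}

We test this as follows. An element $y\in F$ attached to each realisation is standard if $\jmath(y)=\jmath'(y')$ for any two realisations and any two embeddings $\jmath,\jmath':F\to F'$ with $\jmath\iota=\jmath'\iota'$. To see that $y\in\iota(\cH^\flat)$, take equal realisations and a field $F'\supseteq F\hot_{\cH^\flat}F$.

Let $\mathbf t$ be the basis of the Tate module given by $x_n$. Let $X_n$ be the isogenous principally polarised $p$-divisible group over $\O_C$ whose Tate module has the basis $\mathbf tp^a=(p^{a_i}\mathbf t_i)_i$. As part of a realisation, we choose polarised lifts $X_n^\flat$ to $\O_{C^\flat}$ of the reductions modulo $p$. The quasi-isogeny to $\X_0$ identifies $M(X_n^\flat)$ with a lattice in $D\otimes B_{C^\flat}$. Let $\mathbf m$ be any basis of it. The $X_n^\flat$ define a $p$-divisible group over $\bO$, and we write $X_\tau$ for its base change along $\st_\tau$.

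\subsection{Frames}
A natural flag near $\eta$ pulls back to a flag of $\varphi$-submodules of $D\otimes\bB$. Its graded pieces have constant polygon, so they have the form $D'_j\otimes\bB$ for isocrystals $D'_j$ \cite[Theorem~II.2.19]{FS}. Put $D'=\bigoplus_j D'_j$. A \emph{frame} is a $\bB$-linear isomorphism $f:D'\otimes\bB\to D\otimes\bB$ that respects the flags, is $\varphi$-equivariant on the graded pieces, and has standard limit $\st f$. Frames exist: we choose one at $\xi$, and use that elements of $B_F$ and automorphisms of the $\varphi$-modules $D'_j\otimes B_F$ lift to $\bB$.

Given \emph{weights}, that is, sequences of integers $\lambda_1\leq\lambda_2\leq\cdots$, let $p^\lambda$ act on $D'_j$ by $p^{\lambda_j}$. We will repeatedly use the following observation:
\begin{quote}
$(*)$ If $G$ is a block upper triangular matrix over $\bB$ with standard limit, then so is $p^{-\lambda}Gp^\lambda$. The $(i,j)$-block of its limit vanishes if $\lambda_j-\lambda_i\to\infty$.
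\end{quote}

\begin{Proposition}\label{p:frames}
There are times $0=\tau_0\ll\tau_1\ll\dots\ll\tau_l$, and $\tau_{l+1}:=\infty$, with the following data for each $i\leq l$: a natural flag with isoclinic graded pieces, whose direct sum we call $D_i$, a frame $f_i$, and weights $\lambda_i(\tau)$ for $\tau_i\leq\tau\leq\tau_{i+1}$. The times, flags and weights do not depend on the realisation. The matrices $P_{i,\tau}$ defined by
\[\phi^\tau(\mathbf m)=f_i\,p^{\lambda_i(\tau)}P_{i,\tau}\]
satisfy:
\begin{enumerate}
\item $v_r(P_{i,\tau}^{\pm1})$ is bounded below, uniformly in $n$, $\tau$ and $r\in[q^{-1},q]$.
\item For $\tau_i\leq\tau\ll\tau_{i+1}$, the limit $\st P_{i,\tau}$ is an isomorphism of $\varphi$-modules $M(X_\tau)\otimes B_F\to D_i\otimes B_F$.
\item At $\tau=\tau_{i+1}$, the matrix $\st(P_{i+1,\tau}P_{i,\tau}^{-1})$ is standard. The group $\lim X_n$ over $\O_{C^*}$, with its basis $\mathbf tp^a$ and with $\st P_{0,0}$, is standard.
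\item The last flag is the slope filtration of $D=D_l$, and $f_l$ is the identity.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $f$ be a frame of the initial flag. Then $\mathbf t=fG$ with $G$ upper triangular. For any $p$-divisible group over $\O_C$, the comparison map from the Tate module to the Dieudonn\'e module has a matrix over $A_{\mathrm{cris}}$. By duality, its inverse is bounded for each $v_r$ by an absolute constant. Applying this to $x_n$ and to $X_n$ and using $(*)$, we see that $\mathbf m$ and $fp^a$ differ by an element of $\GL_{2g}(\bB)$. We also see that the coordinates of $\mathbf tp^a$ in the basis $fp^a$ have a standard limit. A $p$-divisible group is determined by the resulting modification of vector bundles \cite[\S5]{SW}, so this will give the second claim in part 3.

Suppose now that at time $\tau_i$ we have a natural flag, a frame $f$ and weights $\lambda$ such that $\phi^{\tau_i}(\mathbf m)$ and $fp^\lambda$ differ by $\GL_{2g}(\bB)$. Omit the steps at which $\lambda_{j+1}-\lambda_j$ is bounded, and make the weights constant on each of the resulting blocks by a bounded change. Let $f_i$ be a frame of this coarser flag. By $(*)$, the change of basis is bounded with standard limit. Now refine each block by its Harder--Narasimhan filtration. This is the $i$-th flag, and $f_i$ is a frame for it. If $\phi$ has eigenvalue $p^{\nu_j}$ on the $j$-th graded piece, let its weight at time $\tau$ be
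\[\lambda_j+\nu_j(\tau-\tau_i).\]
Within a block the $\nu_j$ increase strictly, and between blocks the gaps are unbounded at time $\tau_i$. Let $\tau_{i+1}$ be the last time at which the weights are in order, or $\infty$ if they remain in order forever. Then $\tau_i\ll\tau_{i+1}$.

We drop the index $i$ from $P_{i,\tau}$. There are two recursions,
\begin{equation}\label{eq:rec}
P_{\tau+1}=\Psi_\tau\,\phi(P_\tau),\qquad P_{\tau+1}=p^{-\nu}P_\tau\,\phi^\tau(\Phi).
\end{equation}
Here $\Phi$ is the matrix of $\phi$ in the basis $\mathbf m$. The matrix $\Psi_\tau$ is the conjugate, as in $(*)$, of a fixed unipotent matrix over $\bB$. So for $r\in[q^{-1},q]$, we have $v_r(\Psi_\tau-1)\geq\delta(\tau)-O(1)$, where $\delta(\tau)$ is the smallest gap between consecutive weights. For almost all $n$, this is as large as we wish once $\tau-\tau_i$ and $\tau_{i+1}-\tau$ exceed a constant.

In that range, the first recursion shows that
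\[w(q^\tau r):=v_r(P_\tau),\qquad r\in[q^{-1},q],\]
is a well-defined concave function on an interval $[y_0,y_1]$. The second recursion gives $|w(qy)-w(y)|=O(1)$. By concavity, all slopes of $w$ on $[y_0,y_1/q]$ are at least $-O(1)/y_1$. Hence $w\geq w(y_0)-O(1)$ throughout. The same applies to $P_\tau^{-1}$. The boundedly many remaining steps are covered by \eqref{eq:rec}, which also gives bounds for every other $r$. This proves part 1, and allows us to continue at $\tau_{i+1}$. Part 2 follows from $(*)$, since $f_i$ is $\varphi$-equivariant on the blocks.

To see that the process stops, note that the blocks at time $\tau_{i+1}$ are successive extensions of the graded pieces of $D_i$. So the Harder--Narasimhan polygon of $D_{i+1}$ lies on or below that of $D_i$, and it can drop only finitely often. If it does not drop, then each block keeps its slopes, and the $2g$ weights stay the same affine functions of $\tau$ up to order and bounded error. At each $\tau_{i+1}$, two of these functions with different slopes are at bounded distance. This happens at most once for each pair.

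For the last flag the $\nu_j$ are non-decreasing, so it refines the slope filtration. At $\xi$, any additional step is given by a sub-isocrystal of an isoclinic part of $D$. Natural flags are equivariant for $\Lambda$, and $\gamma\xi$ is conjugate to $\xi$ over $L$. So this sub-isocrystal is $\Lambda$-stable. But $\Lambda$ acts irreducibly on each isoclinic part. This gives part 4, because we are free to choose the identity as the last frame.
\end{proof}

\subsection{Trivialisations between consecutive times}
Let $V_i$ be the localisation of $\bO/\fp_{\tau_i}^+$ at $\fp_{\tau_{i+1}}^-$, and let $V_l=\bO/\fp_{\tau_l}^+$. The map $\st_\tau$ identifies $\Frac V_i$ with $k_F$ for $\tau=\tau_i$. It sends $V_i$ to $\O_F$ for $\tau_i\ll\tau\ll\tau_{i+1}$, and to $F$ for $\tau=\tau_{i+1}$. Thus $V_i$ connects the special fibre of $X_{\tau_i}$ with the generic fibre of $X_{\tau_{i+1}}$.

\begin{Proposition}\label{p:track}
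There are $p$-divisible groups $\X_i'$ over $k$ with isocrystal $D_i$, independent of the realisation, and isomorphisms $h_i:(X_n^\flat)_{V_i}\to\X'_{i,V_i}$ such that:
\begin{enumerate}
\item For $\tau_i\leq\tau\ll\tau_{i+1}$, the reduction of $\st P_{i,\tau}$ to $k_F$ is $\st_\tau h_i$.
\item For every time $\tau$ with $\tau_i\ll\tau\leq\tau_{i+1}$, and any two realisations with embeddings $\jmath,\jmath'$ as above, the triples $(X_\tau,\st P_{i,\tau},\st_\tau h_i)$ become isomorphic over $F'$.
\item For almost all $n$, the special fibre of $X_n$ has Dieudonn\'e module $\pi_nM(\X_l')\subseteq D$. Here $\pi_n$ acts by a power of $p$ on each isoclinic part and does not depend on the realisation. Over $\mathbf k$, the map $h_l$ is induced by the $\pi_n^{-1}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
For $\tau_i\ll\tau\ll\tau_{i+1}$ we have $\st P_{\tau+j}=\phi^j\st P_\tau$ for all $j\in\Z$. So $v_r(\st P_\tau^{\pm1})$ is bounded below uniformly in $r$, and $X_\tau$ is isogenous to a constant group. Every non-zero non-unit of $V_i$ is sent to a pseudo-uniformiser by one of these $\st_\tau$. It follows that the Newton polygon is constant over $V_i$. Since $V_i$ is perfect and strictly henselian, the isocrystal is then constant \cite[Lemma~4.3.15]{CS}. So the reduction of $\st P_{\tau_i}$ extends to a trivialisation of it, with matrix $h\in\GL_{2g}(W(V_i)[1/p])$.

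Fix $N$. Truncate the Teichm\"uller expansion of $h$ modulo $p^{N+2}$, and lift its finitely many coefficients to sequences in $C^\flat$. Call the result $\tilde h$. We claim that there is a constant $j_0$ such that for almost all $n$,
\begin{equation}\label{eq:track}
v_r(P_\tau-\phi^\tau\tilde h)\geq N\qquad\text{for }r\in[1,q]\text{ and }\tau_i+j_0\leq\tau\leq\tau_{i+1}-j_0.
\end{equation}
By \eqref{eq:rec}, the formula $w(q^\tau r)=\min(N+1,v_r(P_\tau-\phi^\tau\tilde h))$ defines a concave function on an interval $[y_0,y_1]$, once we remove boundedly many times at both ends. The coefficients of $\tilde h$ have valuation at least $-O(q^{-\tau_{i+1}})$, so $w$ is bounded. Hence $w(y)\geq w(y_0)-O(y/y_1)$. The matrices $\st P_{\tau_i}$ and $\st\phi^{\tau_i}\tilde h$ are defined over $B_F^+$, and their reductions agree modulo $p^{N+2}$. So we may assume $w(y_0)=N+1$, which proves the claim.

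Part 1 follows. Part 2 also follows for $\tau\ll\tau_{i+1}$, once we know that $h$ sends the Dieudonn\'e module to a lattice over $W(k)$ that does not depend on the realisation. This can be checked over $\Frac V_i$, and we do so by induction on $i$. For $i=0$ it holds by Proposition~\ref{p:frames}.3, as $\cH$ has residue field $k$.

Assume it for some $i<l$, and let $\tau=\tau_{i+1}$. Given two realisations, consider the matrix $G=(\st P_\tau)^{-1}\st P'_\tau$ over $B_{F'}$. By $(*)$, the Frobenius matrices in the two rescaled frames have the same limit. So $G$ is an isomorphism of $\varphi$-modules, and it is defined over $B^+_{F'}$. Moreover,
\[\phi^{-j}G=(\st P_{\tau-j})^{-1}\st P'_{\tau-j}\qquad\text{for all }j\geq 0.\]
Thus $v_r(G^{\pm1})$ stays bounded below as $r\to0$, and $G^{\pm1}$ has entries in $W(\O_{F'})[1/p]$. Letting $j\to\infty$ in \eqref{eq:track} shows that $G=(\st_\tau h)^{-1}\st_\tau h'$ over $W(F')[1/p]$. By the induction hypothesis, this lies in $\GL_{2g}(W(F'))$. Hence $G\in\GL_{2g}(W(\O_{F'}))$, which is part 2 at $\tau_{i+1}$.

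By Proposition~\ref{p:frames}.3, the two reduced lattices in $D_{i+1}$ therefore agree. Taking $F'\supseteq F\hot_{\cH^\flat}F$, whose residue field contains $k_F\otimes_kk_F$, shows that this lattice is defined over $k$. This completes the induction.

Finally, for $i=l$ we have $P_\tau=\phi^\tau(P)$, where $\mathbf m=\pi_nP$ and $\pi_n$ is given by the weights extrapolated to $\tau=0$. Letting $\tau\to\infty$ in \eqref{eq:track}, for fixed $n$, shows that the reductions of $P$ and $\tilde h$ agree modulo $p^N$. This gives part 3.
\end{proof}

\section{Degenerating isogenies: points of the moduli space}\label{s:points}
In this section we pass from $p$-divisible groups to points of $S$, and deduce Theorem~\ref{t:main}.

The lattices $\pi_nM(\X_l')$ are self-dual up to scalars, so we may assume that the $\pi_n\pi_{n_0}^{-1}$ are similitudes for a fixed index $n_0$. After absorbing $\pi_{n_0}$ into $\X_l'$, the group $\X:=\X_l'$ is principally polarised, and the $\pi_n$ lie in the centre of its group of polarised self-quasi-isogenies. Let $R=k[\![t_1,\dots,t_d]\!]$ be its deformation ring, with universal group $\cX$. Via $\pi_n$, the groups $X_n^\flat$ define maps $z_n:R\to\O_{C^\flat}$, and hence a map
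\[z:R\to\bO.\]
Shrink $\Lambda$ so that it lies in $\Aut(\X)$. For $\gamma\in\Lambda$, the sequence $(\gamma x_n)$ is again a realisation. Since $\pi_n$ is central, it gives the point $\gamma z$.

\subsection{The limit in the deformation space}
From now on, $\mathbf m$ is the pullback of a fixed basis of $M(\cX_{R^{\mathrm{perf}}})$. For a prime $\fp$ of $V_i$, we call the ideal of all relations modulo $\fp$ between $z(R)$ and the Teichm\"uller coefficients of $h_i$ the \emph{type} at $\fp$. These coefficients are algebraic over the image of $R$.

\begin{Proposition}\label{p:type}
The type at the zero ideal of $V_0$ does not depend on the realisation. The kernel $\fq$ of $R\to V_0$ is $\Lambda$-stable. The valuation on $\Frac(R/\fq)$ defined by $\bO/\fp_0^+$ has residue field $k$.
\end{Proposition}

The rigidity theorem enters through the following lemma.

\begin{Lemma}\label{l:section}
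Let $\tau_i\leq\tau\ll\tau_{i+1}$. Suppose that the kernel $\fq$ of the map $R\to k_F$ induced by $\st_\tau z$ is $\Lambda$-stable. Let $\kappa\subseteq k_F$ be the algebraic closure of $\Frac(R/\fq)$.

Then there is a lift $\sigma:\kappa\to\O_F$ of the inclusion that agrees with $\st_\tau z$ on $R$ modulo a pseudo-uniformiser, with the following property. The resulting rigidity isomorphism
\[M(X_\tau)\otimes B_F\to\sigma^*M(\cX_\kappa)\otimes B_F\xrightarrow{h_i}D_i\otimes B_F\]
equals $u_1^{-1}\st P_{i,\tau}$, where $u_1$ comes via $\iota$ from an automorphism of $D_i\otimes B_{\cH^\flat}$ that depends only on $\fq$ and $\tau$.
\end{Lemma}
\begin{proof}
By the Jacobian criterion, $\fq$ is generated away from some $\Delta\notin\fq$ by functions whose Jacobian matrix has an invertible maximal minor. We have $q^\tau v(z(\Delta))\to0$, whereas $q^\tau v(z(\fq))$ is bounded away from $0$. Newton's method therefore gives maps $z'_n:R/\fq\to\O_{C^\flat}$ such that $q^\tau v(z'_n-z_n)$ is bounded away from $0$. The map $\st_\tau z'$ extends to a lift $\sigma_0:\kappa\to\O_F$. By Proposition~\ref{p:track}.1, the rigidity isomorphism for $\sigma_0$ has the form $u_0^{-1}\st P_{i,\tau}$ with $u_0\in U_\fu(\O_F)$.

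We now apply \S\ref{s:rigid} to $R_0=R/\fq$ and $h=h_i$. The bounded tensors are stable under $\Lambda$, so they are spanned by eigenvectors for its centre. Let $e$ be one of these. Then $\phi^\tau(\pi_ne)=p^{b}e$ for a sequence of integers $b$. By Proposition~\ref{p:tensors}.1, the $\rho_{z'_n}(e)$ have uniformly bounded denominators. The $q^\tau$-th powers of $z_n$ and $z'_n$ agree modulo a fixed pseudo-uniformiser, so the rigidity isomorphisms between them form a bounded sequence. It follows that the coordinates of $p^be$ in the basis $f_ip^{\lambda_i(\tau)}$ lie in $\bB$, and that their limit is
\begin{equation}\label{eq:tensor}
e^*=u_0\cdot h_i(\tilde e).
\end{equation}

We claim that $e^*$ is standard. Write $\lambda=\lambda_i(\tau)$, and let $e_{j_1\dots j_m}$ be the components of $e$ in the frame $f_i$. Their limits are standard, and $e^*$ is the limit of the
\[p^{\,b-\lambda_{j_1}-\dots-\lambda_{j_m}}\,e_{j_1\dots j_m}.\]
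For the indices where the exponent tends to $-\infty$, boundedness forces $\st e_{j_1\dots j_m}=0$. These indices form an upward closed set. So by Proposition~\ref{p:generic}.2, the corresponding components vanish exactly for almost all $n$. The remaining components visibly have standard limits. This proves the claim.

The tensor $h_i(\tilde e)$ is the reduction of $e^*$, so it is standard too. By Proposition~\ref{p:tensors}.2, the annihilator of these tensors is $\fb$. Choose a $\varphi$-stable complement $\fb^c$ to $\fb$ in $\fu$. Multiplication $\exp\fb^c\times\exp\fb\to\exp\fu$ is an isomorphism of varieties, as one sees using the slope grading. Write $u_0=u_1u$ accordingly. Orbits of unipotent groups are closed, so \eqref{eq:tensor} expresses $u_1$ as a polynomial in the $e^*$. Thus $u_1$ has the required form. By Theorem~\ref{t:rigid}, we can change $\sigma_0$ so as to remove the factor $u\in U_\fb(\O_F)$.
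\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:type}]
We prove the three statements for a finite descending chain of primes $\fp$ of the rings $V_l,\dots,V_0$. In each case the second follows from the first, by considering the realisations $(\gamma x_n)$. At the maximal ideal of $V_l$ they hold by Proposition~\ref{p:track}.3.

Suppose that they hold at a prime $\fp$ of $V_i$, and let $\fq\subseteq R$ be the corresponding kernel. If $z(\fq)=0$ in $V_i$, put $\tau=\tau_i$. Otherwise, choose $\tau$ with $q^\tau v(z(\fq))\in[1,q)$, so that $\tau_i\ll\tau\ll\tau_{i+1}$. Given two realisations, let $\tau$ be the later of their two times. For both of them, the kernel of $R$ at $\fp_\tau^+$ is still $\fq$. Since the coefficients of $h_i$ are algebraic over $R/\fq$, the type at $\fp_\tau^+$ is the type at $\fp$. If $\tau=0$ for all realisations, we are done.

If $\tau\gg0$, apply Lemma~\ref{l:section} to both realisations. The section $\sigma$ makes $X_\tau$ a deformation of $\X_i'$, classified by a map $\mu:k[\![t']\!]\to\O_F$ from the polarised deformation ring of $\X'_i$. The generic fibre of $X_\tau$ is trivialised by $h^-:=h_i$ if $\tau\gg\tau_i$, and by $h^-:=h_{i-1}$ if $\tau=\tau_i$. By the lemma and Propositions~\ref{p:frames}.3 and~\ref{p:track}.2, the pair $(\mu,h^-)$ is defined over $\cH^\flat$, and is the same for both realisations.

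By Serre--Tate theory, $\st_\tau z$ is the composition
\[R\to\kappa[\![t']\!]\xrightarrow{1\otimes\mu}\kappa\hot_k\O_{\cH^\flat}\xrightarrow{\sigma\otimes\iota}\O_F,\]
whose first map depends only on the type at $\fp_\tau^+$. The last map is isometric, because $\cH^\flat$ has residue field $k$. So all relations between $z$ and $h^-$ modulo $\fp_\tau^-$ can be computed in the fraction field of $\kappa\hot_k\O_{\cH^\flat}$. Hence the two realisations have the same type at $\fp_\tau^-$. In particular, their two times differ by a bounded amount, and $\fp_\tau^-$ does not depend on the realisation. The fraction field has residue field $\kappa$, so the statement on residue fields carries over as well.

We continue with $\fp_\tau^-$. At each step either $i$ or $\fq$ decreases strictly, so the process ends.
\end{proof}

\subsection{The limit in the Siegel variety}
Suppose now that we are given points $y_n\in S(k)$, with polarised isomorphisms between their $p$-divisible groups and $\X$. For any realisation, Serre--Tate theory lifts $y_n$ to an abelian scheme $A_n$ over $\O_C$ with $p$-divisible group $X_n$. Together with the basis $\mathbf tp^a$, this is a $C$-point of the scheme $S_\infty$, the inverse limit of the covers of $S_C$ of $p$-power level. Let $\zeta\in S_\infty$ be the image of the $C^*$-point $\lim A_n$.

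Let $Y_0$ be a smooth affine open in the smallest closed subvariety of $S_k$ that contains almost all $y_n$, chosen inside the central leaf of $\X$. The $y_n$ with their isomorphisms are points of the Igusa cover, a pro-\'etale $\Aut(\X)$-torsor over the perfection of $Y_0$ \cite[\S4.3]{CS}. We assume that they all lie on one connected component $\operatorname{Spec}I$. This can be achieved by changing the isomorphisms by a sequence in $\Aut(\X)$ that tends to $1$. The ring $I$ is a perfect domain, and the map $I\to\mathbf k$ is injective.

\begin{Proposition}\label{p:global}
Among realisations with a given embedding $\iota$, the point $\zeta$ does not depend on the realisation.
\end{Proposition}
\begin{proof}
The ring $R^+=I[\![t_1,\dots,t_d]\!]$ carries an abelian scheme with $p$-divisible group $\cX$, which gives the $A_n$ modulo $p$. Let $\fq$ and $\kappa$ be as in Lemma~\ref{l:section} for $\tau=0$. We claim that $R^+\otimes_R\kappa\to k_F$ is injective.

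It suffices to consider $R^+\otimes_RR'$ for finite $R/\fq$-algebras $R'\subseteq\kappa$. Write a non-zero element as $\sum b_jf_j$, with $b_j\in I$ linearly independent over $k$ and $f_j\to0$ in $R'$. Let $J$ be the ideal generated by the $f_j$. By the Artin--Rees lemma, a tail of the sum lies in the ideal generated by $\fm_RJ$. In $\bO/\fp_0^+$, this tail has valuation greater than $v(J)$. The remaining finite sum has valuation exactly $v(J)$: by Proposition~\ref{p:type}, the relevant ratios of the $f_j$ reduce into $k$, whereas the $b_j$ remain independent in $\mathbf k$. This proves the claim.

Let $\kappa^+$ be the fraction field of $R^+\otimes_R\kappa$. Since $R\to R^+$ is relatively perfect, $\kappa^+$ is perfect, and the section $\sigma$ of Lemma~\ref{l:section} extends to a map $\kappa^+\to\O_F$ that agrees with the given map on $R^+$ modulo a pseudo-uniformiser. Thus $\lim A_n$ is a Serre--Tate lift of the abelian variety over $\kappa^+$, whose $p$-divisible group is trivialised by $h_0$. By Proposition~\ref{p:type}, this pair over $\kappa^+$ does not depend on the realisation. By Lemma~\ref{l:section} and Proposition~\ref{p:frames}.3, the deformation of the $p$-divisible group is standard, together with its level structure.

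So $\lim A_n$ is the base change of a fixed point of $S_\infty$ along
\[\bigl(W(\kappa^+)\hot_{W(k)}\O_{\cH}\bigr)[1/p]\to C^*.\]
This map is again isometric, and its restriction to $\cH$ is $\iota$, whose image contains $C$. Hence $\zeta$ is the same for all the realisations in question.
\end{proof}

\subsection{Main Theorem}
\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose that $\HO(Z)$ is dense in a non-empty open subset $\mathcal W$ of a residue disc in $S^0$. Choose $\mathbb B$ and $\beta$ as in \S\ref{s:generic}. Choose points $x_n\in\mathbb B(C)\cap\HO(Z)$ whose coordinates have valuations tending to $\beta$, and points $A_n\in Z(C)$ isogenous to them. By the Cartan decomposition, there is a symplectic basis $\mathbf t$ of the Tate module of $x_n$ such that the Tate module of $A_n$ has a basis of the form $\mathbf tp^a$. The $x_n$ converge to $\eta_\beta$. So with these bases they form a realisation, for one of the points $\eta$ above $\eta_\beta$.

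Assume first that $a_{2g}-a_1$ is bounded. After replacing $Z$ by a single Hecke translate, the isogenies are prime to $p$. The special fibres of the $A_n$ define a point of $S(\mathbf k)$. By Serre--Tate theory, its residue disc is identified with $\cM$ over the closed subfield $C'\subseteq C^*$ generated by $C$ and $W(\mathbf k)$. The field $C'$ has value group $\Q$, so $\lim A_n$ lies above the Gauss point $\eta_\beta$ over $C'$. No non-zero analytic function vanishes there. This contradicts $\lim A_n\in Z(C^*)$.

Assume now that $a_{2g}-a_1\to\infty$. Let $y_n$ be the special fibre of $A_n$. Moving the $x_n$ by automorphisms that tend to $1$ does not change their limit, so we may assume that we are in the setting of Proposition~\ref{p:global}. The unbounded gaps of $a$ define a proper parabolic subgroup of $\Sp_{2g}$, whose unipotent radical $N$ satisfies
\[p^aup^{-a}\to1\qquad\text{for all }u\in N(\Q_p).\]
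Replacing $\mathbf t$ by $\mathbf t\,p^aup^{-a}$ therefore gives another realisation with the same $\iota$. By Proposition~\ref{p:track}.3, the quasi-isogeny between the two groups $X_n$ is the identity on their special fibre $\X$. So the new points of $S_\infty$ are the Hecke translates $A_nu$. By Proposition~\ref{p:global}, the stabiliser $\Gamma\subseteq\Sp_{2g}(\Q_p)$ of $\zeta$ contains $N(\Q_p)$.

Let $Z'\subseteq Z$ be the closure of the image of $\zeta$. The group $\Gamma\cap\Sp_{2g}(\Z_p)$ is the $p$-adic geometric monodromy group of the smooth locus of $Z'$. Its Lie algebra is semisimple by Deligne's theorem \cite[\S4.2]{Del}, and it contains $\operatorname{Lie}N$. By Lemma~\ref{l:lie}, the group $\Gamma$ is open. By a theorem of Tits \cite{Pr}, an unbounded open subgroup of $\Sp_{2g}(\Q_p)$ is the whole group. So $Z'$ contains the full $\Sp_{2g}(\Q_p)$-Hecke orbit of a point. Such an orbit is Zariski dense in a connected component of $S_C$, because congruence subgroups of $\Sp_{2g}(\Z[1/p])$ are dense in $\Sp_{2g}(\R)$. This contradicts $\dim Z<d$.
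\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:jac}]
The closure of the Torelli locus has dimension $3g-3<d$. By \cite[Theorem~1.7]{MP}, the points of $S^0$ of Picard number greater than one are nowhere dense. At all other points, any isogeny to a principally polarised abelian variety respects the polarisations up to a scalar. So the claim follows from Theorem~\ref{t:main}.
\end{proof}

\section{Open questions: positive $p$-rank}\label{s:open}
The assumption on the $p$-rank was used to obtain open monodromy in Proposition~\ref{p:monodromy}. In positive $p$-rank, the monodromy lies in a parabolic subgroup, and the point $\zeta$ need not be Zariski dense. For example, the $A_n$ can converge to a canonical lift. One then has to control the direction from which they approach the closure of $\zeta$, and our argument does not do this.

\begin{Question}
In positive $p$-rank, is the leading term of an algebraic function at $(A_n)$ independent of the realisation, even when the function vanishes at $\zeta$?
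\end{Question}

\end{document}
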